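\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\One}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\dd}{\,{\rm d}}

\begin{document}

\title[Non-cutoff Boltzmann near vacuum]{De Giorgi argument in the presence of vacuum: global $L^\infty$ solutions of large amplitude to the non-cutoff Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global solutions of the Boltzmann equation without angular cutoff in the whole space, for bounded measurable data near the vacuum or near any Maxwellian solution of finite mass. The data decay polynomially, and need neither regularity nor a lower bound. Their amplitude may be arbitrarily large, provided that the mass, or the relative entropy, is small in terms of it. The result holds for $-2<\gamma<1$, for every angular singularity, and for the Landau equation. The solutions scatter to free transport, which is not possible in general when $\gamma\le-2$. The main tool is a De Giorgi argument that does not require uniform ellipticity. For twice differentiable data, the solutions of the Boltzmann equation are classical and unique.

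\smallskip
\noindent{\bf keywords:} Boltzmann, Landau, vacuum, global Maxwellians, De Giorgi argument, scattering.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setup and Objective}
We study the Cauchy problem
\begin{equation}\label{BE}
\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad F|_{t=0}=F_0\ge0,\qquad (x,v)\in\R^3\times\R^3 .
\end{equation}
The Boltzmann collision operator is
\[
Q(G,F)=\iint_{\R^3\times\mathbb S^2}|z|^\gamma b(\cos\theta)\,(G_*'F'-G_*F)\dd\sigma\dd v_*,\qquad
v'=\frac{v+v_*+|z|\sigma}2,\quad v_*'=\frac{v+v_*-|z|\sigma}2,
\]
where $z=v-v_*$ and $\theta$ is the angle between $z$ and $\sigma$. As usual $b$ is supported in $\theta\le\pi/2$. With $\beta(\theta)=2\pi\sin\theta\,b(\cos\theta)$, we assume
\begin{equation}\label{kernel}
-2<\gamma<1,\qquad C^{-1}\theta^{-1-2s}\le\beta(\theta)\le C\theta^{-1-2s}\quad\text{on }(0,\pi/2],\qquad 0<s<1 .
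\end{equation}
This covers the inverse power laws $\gamma=1-4s$ with $0<s<3/4$. For $\phi\in C^2_c(\R^3)$, the weak form of $Q$ is
\begin{equation}\label{weak}
\int Q(G,F)\phi\dd v=\iint G_*F\,|z|^\gamma\cA\phi\dd v\dd v_*,\qquad
\cA\phi=\int_0^{\pi/2}\beta(\theta)\Av[\phi(v')-\phi(v)]\dd\theta ,
\end{equation}
where $\Av$ is the average over the azimuthal angle. We include the Landau operator as the case $s=1$. It is given by \eqref{weak} with $\cA\phi=(|z|^2I-z\otimes z):\nabla^2\phi(v)-4z\cdot\nabla\phi(v)$.

Our interest is in a cloud of gas that expands into empty space. The explicit solutions of this kind are the vacuum $\cM=0$ and the \emph{global Maxwellians} \cite{Lev}
\[
\cM(t,x,v)=e^{-q(x-tv,\,v)},\qquad q(y,v)=a_1|y|^2+a_2\,y\cdot v+a_3|v|^2+\Omega\cdot(y\times v)+(\text{affine function}),
\]
where the quadratic part of $q$ is positive definite. Their mass is finite and can be as large as one likes. We measure the distance to these solutions by
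\[
\cH(F|\cM)=\iint\Big(F\log\frac F\cM-F+\cM\Big)\dd x\dd v\quad\text{if }\cM\ne0,\qquad \cH(F|0)=\iint F\dd x\dd v .
\]
We also set
\[
F^\sharp(t,x,v)=F(t,x+tv,v),\qquad \|F\|_k=\operatorname*{ess\,sup}_{x,v}\,(1+|x|^2+|v|^2)^{k/2}|F(x,v)| .
\]
Throughout the paper
\begin{equation}\label{k}
k>3+(\gamma+2s)_+ .
\end{equation}
A \emph{weak solution} is a function $F\ge0$, weak-$*$ continuous in time and with $\|F^\sharp(t)\|_k$ locally bounded, that satisfies \eqref{BE} in the sense of distributions. By \eqref{k} the integral \eqref{weak} converges absolutely, so no renormalization is involved.

The objective is a global theory for \eqref{BE} in this weighted $L^\infty$ class.

\subsection{Significance and Main Result}
Under angular cutoff there are two classical global theories in $L^\infty$. One concerns data near a constant equilibrium \cite{Ukai}. Duan, Huang, Wang and Yang \cite{DHWY} showed that it tolerates large amplitudes when suitable integral quantities, including the relative entropy, are small. The other concerns data near the vacuum. It goes back to Illner and Shinbrot \cite{IS}, and was extended to polynomial tails in \cite{BT} and to data near global Maxwellians in \cite{Tos,AG,BGGL}. Both theories treat the gain and loss terms separately, which is impossible without cutoff.

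The first theory now has a non-cutoff counterpart. After the Sobolev results of \cite{AMUXY,GS}, Alonso, Morimoto, Sun and Yang \cite{AMSY} obtained global solutions on the torus for small perturbations in weighted $L^2\cap L^\infty$, by a De Giorgi argument. Silvestre and Snelson \cite{SS} then gave a proof by barriers and conditional regularity. Both proofs use that the density stays bounded below, so that $Q(F,\cdot)$ is uniformly elliptic. For rough data with vacuum, short-time existence was proved for soft potentials in \cite{HST}. For general data one has the renormalized solutions of \cite{AV}.

The second theory has, to our knowledge, been available without cutoff only for smooth data. Luk \cite{Luk} proved stability of the vacuum for the Landau equation with $-2<\gamma<0$. Chaturvedi treated the Boltzmann equation with $0<\gamma+2s\le2$ \cite{Ch1} and the Landau equation with hard potentials \cite{Ch2}. These results require smallness in high-order Sobolev norms with exponential velocity weights. He and Li \cite{HL} proved stability of a global Maxwellian for soft potentials by propagating analytic regularity. For very soft potentials, linear stability of global Maxwellians for the Landau equation is studied in \cite{CL}.

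Our main theorem provides the $L^\infty$ theory, and it does not require the amplitude to be small.

\begin{thm}\label{main}
Let $-2<\gamma<1$ and $0<s\le1$, and let $k$ satisfy \eqref{k}. Let $\cM$ be the vacuum or any global Maxwellian. There are $C_*,\delta_*>0$, depending only on the kernel, $k$ and $\cM$, such that the following holds for measurable $F_0\ge0$.

\smallskip\noindent
{\rm(a)} If $\|F_0-\cM(0)\|_k\le\delta_*$, then \eqref{BE} has a global weak solution with
\[
\|F^\sharp(t)-\cM(0)\|_k\le C_*\|F_0-\cM(0)\|_k\qquad\text{for all }t\ge0 .
\]
{\rm(b)} For every $A\ge1$ there is $\epsilon_*>0$ such that, if
\[
\|F_0\|_k\le A\qquad\text{and}\qquad\cH(F_0|\cM(0))\le\epsilon_*,
\]
then \eqref{BE} has a global weak solution with
\[
\|F^\sharp(t)\|_k\le C_*A,\qquad \cH(F(t)|\cM(t))\le\cH(F_0|\cM(0))\qquad\text{for all }t\ge0 .
\]
In both cases the solution scatters: there is $F_\infty$ with $\|F_\infty\|_k<\infty$ such that
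\begin{equation}\label{scatter}
\Big|\iint(F^\sharp(t)-F_\infty)\,\phi\dd x\dd v\Big|\le C_\phi\,(1+t)^{-2-\gamma}\qquad\text{for all }\phi\in C^2_c(\R^6).
\end{equation}
\end{thm}

When $\cM=0$, part (b) says that bounded data of small mass have global bounded solutions. For more regular data we also obtain uniqueness. A \emph{classical} solution is a $C^1$ solution that satisfies the equation pointwise.

\begin{thm}\label{classical}
Assume \eqref{kernel}, let $k\ge14+\frac4{1-s}$, and let $\cM$ be as above. For every $A\ge1$ there is $\epsilon_*>0$ with the following property. If $F_0\ge0$ satisfies
\[
\|F_0\|_k+\|\nabla^2_{x,v}F_0\|_9\le A,\qquad \cH(F_0|\cM(0))\le\epsilon_*,
\]
then \eqref{BE} has a global classical solution, and there is $F_\infty$, such that
\[
\|F^\sharp(t)\|_k+\|\nabla^2_{x,v}F^\sharp(t)\|_9\le C,\qquad \|F^\sharp(t)-F_\infty\|_6\le C(1+t)^{-2-\gamma}.
\]
It is the only non-negative classical solution with datum $F_0$ for which $\|F^\sharp(t)\|_9+\|\nabla_{x,v}^2F^\sharp(t)\|_9$ is locally bounded.
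\end{thm}

As far as we know, even for smooth data these are the first non-cutoff Boltzmann results near the vacuum when $\gamma+2s\le0$, and near a global Maxwellian of arbitrary mass when $\gamma>0$. We add three comments on the hypotheses.

\begin{itemize}
\item Condition \eqref{k} says exactly that the density $\int F\dd v$ and the coefficient $\int F_*|z|^{\gamma+2s}\dd v_*$ of the singular part of $Q$ are finite for every $F$ in the class. Part (a) allows infinite mass and energy.
\item For $\gamma\le-2$, collisions remain effective for all time, and solutions cannot scatter to a general state. See Remark~\ref{sharp}.
\item The scaling $F\mapsto\lambda F(\lambda t,\lambda x,v)$ multiplies the mass by $\lambda^{-2}$. An $\epsilon_*$ independent of $A$ would therefore give global bounded solutions for all bounded, compactly supported data.
\end{itemize}

We do not prove uniqueness or smoothing for the rough solutions of Theorem~\ref{main}; see \cite{HST,DS} for results that assume lower bounds and some regularity. The range $\gamma\le-2$, which contains the Coulomb case, is not treated.

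\subsection{Notations}
We write $X=(x,v)$, $\jb X=(1+|X|^2)^{1/2}$ and $w_\ell=\jb X^{-\ell}$, and abbreviate $w=w_k$. The space with norm $\|\cdot\|_\ell$ is $L^\infty_\ell$. We reserve
\[
k_*=\min\{k,7\},\qquad \nu(X)=\jb x^{3-k_*}\jb X^\gamma .
\]
Note that $k_*$ also satisfies \eqref{k}. The function $\nu$ plays the role of a collision frequency. Constants may depend on the kernel, on the weights and on $\cM$. They are independent of the truncation index $n$ unless written $C_n$.

\subsection{Methodology and organization}
A change of variables turns \eqref{BE} into a problem on a finite time interval. On this interval we compare the solution with a barrier $W\approx w$, as in \cite{Sil,IMS,SS,GHS}. For hard potentials $\nu$ is unbounded, but fast particles cross the cloud quickly. We encode this in $W$ by a bounded factor that increases along trajectories, in the spirit of \cite{LP,Ali}. This proves part (a).

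For large amplitudes $W$ is no longer a supersolution, and the gas may have vacuum regions anywhere, so a De Giorgi argument of the usual kind \cite{GIMV,AMSY} is not available. The key observation is that \emph{the barrier can only fail where the gas is dense}. The set $S$ on which it fails has small measure, and the collision operator is elliptic on $S$. We therefore iterate on the measure of the level sets inside $S$ alone. Velocity regularity is needed only on $S$, and the gain in $x$ comes from an averaging lemma that needs no ellipticity. From \cite{AMSY} we take the use of weighted level sets, and the remark that the $L^1$ norm of the defect in their equation is controlled by integration.

Section~\ref{tools} collects the tools. Section~\ref{linear} contains the barrier and the De Giorgi argument for the linear equation. Sections~\ref{local} and~\ref{global} prove Theorem~\ref{main}, and Section~\ref{regular} proves Theorem~\ref{classical}.

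\section{Technical Toolbox}\label{tools}

\subsection{Compactification of time}
We use the kinetic version of the lens transform (compare \cite{Tao,HL}). Put
\[
\tau=\arctan t,\qquad y=x\cos\tau,\qquad p=\frac v{\cos\tau}-x\sin\tau,\qquad f(\tau,y,p)=F(t,x,v).
\]
At each time this map preserves volume, and
\[
(x-tv,\,v)=(y\cos\tau-p\sin\tau,\ y\sin\tau+p\cos\tau).
\]
So $f(\tau)$ is $F^\sharp(t)$ composed with a rotation of $\R^6$, and $\|f(\tau)\|_\ell=\|F^\sharp(t)\|_\ell$. At fixed $(t,x)$ the velocity is translated and dilated, which multiplies $Q$ by $\cos^{3+\gamma}\tau$. Also ${\rm d}t={\rm d}\tau/\cos^2\tau$.

\emph{From now on we write $(t,x,v)$ for $(\tau,y,p)$.} Equation \eqref{BE} becomes
\begin{equation}\label{lens}
Tf:=(\partial_t+v\cdot\nabla_x-x\cdot\nabla_v)f=\kappa(t)\,Q(f,f),\qquad \kappa(t)=\cos^{1+\gamma}t,\qquad 0\le t<\frac\pi2 .
\end{equation}
The coefficient $\kappa$ is integrable precisely when $\gamma>-2$. The characteristics of $T$ are rotations, so $Tw_\ell=0$. We denote by $M$ the image of $\cM$. It satisfies $TM=0$, it is zero or a Maxwellian in $v$ at each $(t,x)$, and it is bounded in the Schwartz class uniformly in $t$.

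\subsection{Truncated kernels}
Let $Q_n=Q_n^+-Q_n^-$ be the Boltzmann operator in which $|z|^\gamma$ and $\beta$ are replaced by
\[
\Gamma_n(|z|)=\min\{|z|^\gamma,n\},\qquad
\beta_n=\begin{cases}\min\{\beta,n\},&s<1,\\ 48n^3\One_{\theta\le1/n},&s=1.\end{cases}
\]
Define $b_n$ and $\cA_n$ accordingly, and set $m_n(L)=\int\beta_n(\theta)\min\{\theta^2L^2,1\}\dd\theta$. Then for each $L\ge1$,
\begin{equation}\label{mn}
\beta_n\le C\theta^{-1-2s},\qquad m_n(L)\le CL^{2s},\qquad \liminf_{n\to\infty}m_n(L)\ge cL^{2s}.
\end{equation}
We have $v'-v=-\sin^2\frac\theta2\,z+\frac12|z|\sin\theta\,e$, where $e$ runs over the unit circle orthogonal to $z$. Taylor's formula gives
\begin{equation}\label{An}
|\cA_n\phi|\le C\|\phi\|_{C^2}\jb z^{2s},\qquad \cA_n\phi\to\cA\phi\quad\text{pointwise}.
\end{equation}

We need the following form of the Carleman representation and the cancellation lemma \cite{ADVW,Sil}. For fixed $v$ and $\theta$, the vectors $v_*'-v$ and $v'-v$ are orthogonal, have lengths $|z|\cos\frac\theta2$ and $|z|\sin\frac\theta2$, and their directions form a uniformly distributed orthonormal pair. Take $u=v_*'$ as the variable in the gain term, and put
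\[
r=|v-u|,\qquad h=r\tan\tfrac\theta2\le r,\qquad \tilde\Gamma=\cos^{-3}\tfrac\theta2\;\Gamma_n\big(r/\cos\tfrac\theta2\big).
\]
Then $\tilde\Gamma\approx\Gamma_n(r)$, $|\tilde\Gamma-\Gamma_n(r)|\le C\theta^2r^\gamma$, and
\begin{equation}\label{rep}
Q_n(G,\varphi)(v)=\iint G(u)\,\beta_n\tilde\Gamma\,\Av[\varphi(v+he)-\varphi(v)]\dd\theta\dd u+c_G(v)\varphi(v),\qquad |c_G|\le C\int|G(u)|r^\gamma\dd u .
\end{equation}
Here $\Av$ is the average over unit vectors $e\perp(v-u)$. It follows that, for scalar or vector valued $\varphi$,
\begin{equation}\label{square}
\begin{gathered}
2\varphi\cdot Q_n(G,\varphi)=Q_n(G,|\varphi|^2)+c_G|\varphi|^2-D_G(\varphi),\\
D_G(\varphi)=\iint G(u)\,\beta_n\tilde\Gamma\,\Av|\varphi(v+he)-\varphi(v)|^2\dd\theta\dd u .
\end{gathered}
\end{equation}

\subsection{The collision operator on polynomial weights}
For $\ell\ge k_*$ and $X'=(x,v+he)$, define
\[
K_\ell(X,u)=r^\gamma\Big(1+\frac r{\jb X}\Big)^{2s}w_\ell(X)+r^\gamma\int_0^{\pi/2}\theta^{-1-2s}\Av\big[w_\ell(X')\One_{\jb{X'}<\jb X/2}\big]\dd\theta .
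\]

\begin{lem}\label{weights}
{\rm(a)} We have $\int w_\ell(x,u)K_\ell(X,u)\dd u\le C\nu w_\ell(X)$. For $|X|\le R$ we have $K_\ell(X,u)\le C_R\,r^\gamma\jb u^{2s}$.

\noindent
{\rm(b)} Let $\varsigma=2$ or $2s<\varsigma<2$. Suppose that $|\varphi|\le w_\ell$ and that, for every great circle of vectors $e$,
\[
\big|\Av[\varphi(X')-\varphi(X)]\big|\le(h/\jb X)^\varsigma\,w_\ell(X)\qquad\text{whenever }h\le\jb X/2 .
\]
Then
\[
|Q_n(G,\varphi)|\le C\int|G(x,u)|K_\ell(X,u)\dd u\le C\|G\|_\ell\,\nu w_\ell .
\]
In particular this holds, up to a constant, if $|\varphi|\le w_\ell$ and $|\nabla_v^2\varphi|\le w_{\ell+2}$. When $s<1$, it also holds for $Q$.
\end{lem}

\begin{proof}
(a) If $\jb{X'}<\jb X/2$, then $\jb X/2\le h\le\frac32\jb X$. In particular $\theta\ge c/r$, which gives the second bound.

For the first bound, dilate the velocities by $\jb x$. This produces the factor $\jb x^{3-\ell}\le\jb x^{3-k_*}$ and reduces us to $x=0$. By \eqref{k}, splitting into $r\le\jb v/2$, $r\ge2\jb v$ and the rest,
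\[
\int\jb u^{-\ell}r^\gamma(1+r/\jb v)^{2s}\dd u\le C\jb v^\gamma .
\]
In the second term of $K_\ell$ we use as variables $v'=v+he$ and $u$, which lies in the plane $E=v+e^\perp$. Polar coordinates and ${\rm d}h\approx r\dd\theta$ give ${\rm d}u\dd\theta\dd e\approx h^{-2}\dd v'\dd_Eu$. By orthogonality,
\[
|u|^2+|v'|^2=|v|^2+|u+v'-v|^2\ge|v|^2 .
\]
Since $\jb{v'}<\jb v/2$, we get $\jb u\ge c\jb v$ and hence $\jb u\ge cr$. As $\theta\approx h/r$ and $h\approx\jb v$, the second term contributes at most
\[
C\int\jb{v'}^{-\ell}\,\jb v^{-3-2s}\int_{\jb v/2}^\infty r^{-\ell+\gamma+1+2s}\,r\dd r\dd v'\le C\jb v^{\gamma-\ell}.
\]

(b) For all $h$,
\[
\big|\Av[\varphi(X')-\varphi(X)]\big|\le C\min\{(\theta r/\jb X)^\varsigma,1\}\,w_\ell(X)+\Av\big[w_\ell(X')\One_{\jb{X'}<\jb X/2}\big].
\]
Insert this in \eqref{rep} and use \eqref{mn} and part (a).
\end{proof}

Since $\Gamma_n$ and $\beta_n$ are bounded, the same proof with $\gamma=0$ and a small $s$ shows that
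\begin{equation}\label{bounded}
\|Q_n^\pm(G,\varphi)\|_\ell\le C_n\|G\|_\ell\|\varphi\|_\ell .
\end{equation}

We also need a weak bound. Let $\|\cdot\|_*$ be the norm dual to $C^2(\R^3_v)$.

\begin{lem}\label{dual}
Let $|G|\le A\jb v^{-k}$ and $\chi\in C_c^\infty(\R^3)$. Then $\|\chi Q_n(G,g)\|_*\le C_\chi A\|g\|_{L^1_v}$.
\end{lem}

\begin{proof}
Let $\phi$ be supported in $B_R$, with $R\ge1$. It suffices to bound $\int|G_*||z|^\gamma|\cA_n\phi|\dd v_*$ by $CA\|\phi\|_{C^2}$, uniformly in $v$. For $|v|\le4R$ this follows from \eqref{An} and \eqref{k}. For $|v|>4R$, only collisions with $|v'|\le R$ contribute. For these $|v'-v|\le|v'-v_*|$, so $|v_*|\ge|v|/2$ and $1\le|z|\le3|v_*|$. Now use \eqref{An} and \eqref{k} again.
\end{proof}

\subsection{Coercivity and velocity averaging}
Let $\varrho_\delta$ be a standard mollifier in $v$, with $0<\delta\le1$.

\begin{lem}\label{coercive}
Let $0\le G\le A\jb v^{-k}$, $\int G\dd v\ge\eta>0$ and $\chi\in C_c^\infty(\R^3)$. Then
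\[
\|\chi g-\varrho_\delta*(\chi g)\|_{L^2_v}^2\le\frac{C(A,\eta,\chi)}{m_n(1/\delta)}\Big(\int D_G(g)\dd v+\|g\|_{L^2_v}^2\Big).
\]
\end{lem}

\begin{proof}
We use two facts from \cite{ADVW}. For $H\ge0$, with $\xi^-=(\xi-|\xi|\sigma)/2$,
\[
\iiint b_nH_*(\varphi'-\varphi)^2\dd\sigma\dd v_*\dd v\ge c\int|\hat\varphi(\xi)|^2\int b_n\Big(\frac\xi{|\xi|}\cdot\sigma\Big)\big(\hat H(0)-|\hat H(\xi^-)|\big)\dd\sigma\dd\xi .
\]
Moreover $\hat H(0)-|\hat H(\xi)|\ge c\min\{|\xi|^2,1\}$, where $c$ depends only on a lower bound for the mass of $H$ and on upper bounds for $\int H\jb v\dd v$ and the entropy.

Choose $r_0$ small and $R_0$ large so that $H=G\One_{|v|\le R_0}\One_{|v-v_0|\ge2r_0}$ has mass at least $\eta/2$ for every $v_0$. By a partition of unity we may assume that $\chi$ is supported in $B(v_0,r_0)$. Write
\[
(\chi g)'-\chi g=\chi'(g'-g)+(\chi'-\chi)g .
\]
If $H_*\chi'\ne0$, then $c\le|z|\le C$, because $|v'-v_*|\le|z|\le\sqrt2|v'-v_*|$. Hence $\Gamma_n\ge c$ there. If $H_*\ne0$, then $|\chi'-\chi|\le C\theta$. Finally $\int D_G(g)\dd v=\iiint\Gamma_nb_nG_*(g'-g)^2$. Applying the two facts to $\varphi=\chi g$, we obtain
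\[
\int m_n(|\xi|)\,|\widehat{\chi g}|^2\dd\xi\le C\int D_G(g)\dd v+C\|g\|_{L^2_v}^2 .
\]
To conclude, note that $m_n(|\xi|)\ge m_n(1/\delta)\min\{\delta^2|\xi|^2,1\}\ge c\,m_n(1/\delta)|1-\hat\varrho_\delta(\xi)|^2$.
\end{proof}

The next lemma is a variant of the averaging lemmas of \cite{GLPS,DLM}, in the form that the iteration needs.

\begin{lem}\label{average}
Let $I=[t_0,t_1]\subset[0,2]$. Let $g$ be supported in $|v|\le R$, with $g(t_0)=0$ and $(\partial_t+v\cdot\nabla_x)g=\Sigma$ on $I$. Suppose that
\[
\sup_{t\in I}\|g(t)\|_{L^1_{x,v}}+\|g\|^2_{L^2(I\times\R^6)}+\int_I\!\int\|\Sigma(t,x,\cdot)\|_*\dd x\dd t\le\mu .
\]
Then, for $\|\phi\|_{C^2}\le1$ and $0<d\le1$,
\[
\Big|\Big\{(t,x)\in I\times\R^3:\ \Big|\int g\phi\dd v\Big|>d\Big\}\Big|\le C_R\,d^{-3}\mu^{22/21}.
\]
\end{lem}

\begin{proof}
Extend $g$ and $\Sigma$ by zero outside $I$. For dyadic $N\ge1$, let $g_N,\Sigma_N$ be their Littlewood--Paley pieces in $x$, and put $\zeta=N^{6/7}$. On $I$ we have $\int g_N\phi\dd v=P_N+P_N'$, where
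\[
P_N=\int\!\!\int_0^\infty\zeta e^{-\zeta\tau}g_N(t-\tau,x-\tau v,v)\phi(v)\dd\tau\dd v,\qquad
P_N'=\int\!\!\int_0^\infty e^{-\zeta\tau}\Sigma_N(t-\tau,x-\tau v,v)\phi(v)\dd\tau\dd v .
\]
Take the Fourier transform of $P_N$ in $(t,x)$, with dual variables $(\xi_0,\xi)$. Since
\[
\int_{|v|\le R}\frac{\zeta^2\dd v}{\zeta^2+(\xi_0+v\cdot\xi)^2}\le\frac{C\zeta}{|\xi|},
\]
the Cauchy--Schwarz inequality gives $\|P_N\|_{L^2}^2\le CN^{-1/7}\mu$.

In $P_N'$, the distribution $\Sigma(t-\tau,y,\cdot)$ is tested against $\phi(v)N^3\Psi(N(x-y-\tau v))$, where $\Psi$ is a fixed Schwartz function. The $C^2(B_{R+1})$ norm of this test function has integral in $x$ at most $C(1+\tau N)^5$: two powers come from the derivatives and three from the supremum in $v$. Hence $\|P_N'\|_{L^1}\le C\zeta^{-1}(N/\zeta)^5\mu=CN^{-1/7}\mu$.

The frequencies below $N_0$ contribute at most $CN_0^3\mu$ pointwise. If $\mu/d$ is small, choose $N_0\approx c(d/\mu)^{1/3}\ge1$ so that this is at most $d/3$. Summing over $N>N_0$ and using Chebyshev's inequality, we bound the measure by $Cd^{-2}N_0^{-1/7}\mu\le Cd^{-3}\mu^{22/21}$. If $\mu/d$ is not small, the measure is at most $2\mu/d\le C(\mu/d)^{22/21}$.
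\end{proof}

\section{Linear Theory: A priori Estimates}\label{linear}

In this section $G\ge0$ is given and we study
\begin{equation}\label{lin}
Tf=\kappa\,Q_n(G,f).
\end{equation}
Solutions and subsolutions are absolutely continuous along almost every characteristic. Since $Q_n^+(G,\cdot)$ preserves positivity and $Q_n^-(G,\cdot)$ is a multiplication, we have
\begin{equation}\label{kato}
\One_{\varphi>0}\,Q_n(G,\varphi)\le Q_n(G,\varphi_+).
\end{equation}
Together with \eqref{bounded} and Gronwall's inequality for $\|\varphi_+\|_\ell$, this gives the \emph{comparison principle}: if $G$ and $\varphi$ are bounded in $L^\infty_\ell$, $T\varphi\le\kappa Q_n(G,\varphi)$ and $\varphi(t_0)\le0$, then $\varphi\le0$ for $t\ge t_0$.

\subsection{The barrier}
Fix $\alpha\in(\gamma_+,1)$, put $c_0=(1-\alpha)/2$, and define
\[
\psi=\frac{x\cdot v}{\jb x^\alpha\jb X^{2-\alpha}},\qquad \omega=\Big(\frac{\jb X}{\jb x}\Big)^\alpha .
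\]
Then $|\psi|\le1$ and $|\nabla_v^j\psi|\le C\jb X^{-j}$ for $j=1,2$. By Lemma~\ref{weights},
\begin{equation}\label{C1}
|Q_n(G,(2+\psi)w_\ell)|\le C_1\|G\|_\ell\,\nu w_\ell ,
\end{equation}
with one constant $C_1$ for the finitely many exponents $\ell$ that we use. We also have, for some $a>0$,
\begin{equation}\label{kn}
\kappa\nu\le\jb X^{-a}(\kappa+\omega).
\end{equation}
Indeed, if $\gamma<0$ then $\nu\le\jb X^\gamma$. If $\gamma\ge0$, then $\kappa\le1$ and $\nu/\omega=\jb x^{3+\gamma-k_*}(\jb X/\jb x)^{\gamma-\alpha}$, where both exponents are negative.

\begin{lem}\label{barrier}
For every $N>0$ there is a bounded increasing function $\lambda_N(t)=\int_0^t(2+C_N\kappa)$ on $[0,\pi/2]$ such that $W_{N,\ell}=e^{\lambda_N}(2+\psi)w_\ell$ satisfies
\begin{equation}\label{TW}
TW_{N,\ell}\ge e^{\lambda_N}\big[N\kappa\nu+c_0(\kappa+\omega)\big]w_\ell .
\end{equation}
\end{lem}

\begin{proof}
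Since $T\jb X=0$,
\[
T\psi=\frac{|v|^2-|x|^2-\alpha(x\cdot v)^2\jb x^{-2}}{\jb x^\alpha\jb X^{2-\alpha}}
\ge\frac{(1-\alpha)\jb X^2-2\jb x^2}{\jb x^\alpha\jb X^{2-\alpha}}\ge2c_0\omega-2 .
\]
Hence $TW_{N,\ell}\ge e^{\lambda_N}(C_N\kappa+2c_0\omega)w_\ell$. Where $\jb X^a\ge N/c_0$, inequality \eqref{kn} gives $N\kappa\nu\le c_0(\kappa+\omega)$. Elsewhere $\nu$ is bounded. So \eqref{TW} holds if $C_N$ is large.
\end{proof}

For $\Lambda>0$ we abbreviate $W^\Lambda=W_{C_1\Lambda,k}$ and $\lambda^\Lambda=\lambda_{C_1\Lambda}$. Thus
\[
w\le e^{-\lambda^\Lambda}W^\Lambda\le3w ,
\]
and $W^\Lambda$ is a supersolution of \eqref{lin} whenever $G\le\Lambda w$. The next lemma shows where this fails when $G$ is larger.

\begin{lem}\label{defect}
Let $\Lambda,A'>0$. There are $R,\eta,C>0$ such that, if $0\le G\le A'w$, then
\[
TW^\Lambda-\kappa Q_n(G,W^\Lambda)\ge-C\kappa\One_S,\qquad
S=\Big\{(t,X):\ |X|\le R,\ \int(G-\Lambda w)_+(t,x,u)\dd u\ge\eta\Big\}.
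\]
\end{lem}

\begin{proof}
Write $G=\min\{G,\Lambda w\}+H$, so that $0\le H\le A'w$. By \eqref{C1} and \eqref{TW}, the left side is at least
\[
e^{\lambda^\Lambda}\big[c_0(\kappa+\omega)w-\kappa|Q_n(H,(2+\psi)w)|\big].
\]
By \eqref{C1} and \eqref{kn}, this is non-negative for $|X|>R$ if $R$ is large, and it is at least $-C\kappa$ for $|X|\le R$. For $|X|\le R$, Lemma~\ref{weights} also gives
\[
|Q_n(H,(2+\psi)w)|\le C_R\int H(u)\,|v-u|^\gamma\jb u^{2s}\dd u .
\]
The functions $\jb u^{-k}|v-u|^\gamma\jb u^{2s}$, $|v|\le R$, are uniformly integrable in $u$. So the right side is less than $c_0\min_{|X|\le R}w$ when $\int H\dd u<\eta$ and $\eta$ is small.
\end{proof}

\subsection{De Giorgi iteration}
We now show that a barrier which fails only on a small set $S$ still controls the solution, up to an arbitrarily small loss.

\begin{prop}\label{DG}
Let $I=[t_0,t_1]\subset[0,\pi/2)$, $\Lambda>0$, $A'\ge K_0\ge1$ and $0<d_0\le1$. There is $\epsilon>0$ with the following property. Let $f_n\in L^\infty(I;L^1_{x,v})$ solve \eqref{lin} on $I$ with coefficient $G_n$. Assume that
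\[
0\le f_n,\,G_n\le A'w,\qquad f_n(t_0)\le K_0W^\Lambda(t_0),\qquad \sup_{t\in I}\|(G_n(t)-\Lambda w)_+\|_{L^1_{x,v}}\le\epsilon .
\]
Then
\[
\lim_{n\to\infty}\ \sup_{t\in I}\big\|\big(f_n-(K_0+d_0)W^\Lambda\big)_+(t)\big\|_{L^1_{x,v}}=0 .
\]
\end{prop}

\begin{proof}
Constants may depend on $I,\Lambda,A'$. Note that $\kappa\approx1$ on $I$. Let $S_n$ be the set of Lemma~\ref{defect} for $G_n$, restricted to $t\in I$. Then $|S_n|\le C\epsilon$. For $K_0\le K\le K_0+1$ put
\[
g=(f_n-KW^\Lambda)_+,\qquad \mu_n(K)=|S_n\cap\{g>0\}|,\qquad \mu(K)=\limsup_{n\to\infty}\mu_n(K).
\]

\smallskip\noindent
\emph{Step 1: $L^1$ estimate.} We have $g(t_0)=0$. By Lemma~\ref{defect} and \eqref{kato},
\begin{equation}\label{level}
Tg=\kappa Q_n(G_n,g)+C\One_{S_n\cap\{g>0\}}-\mathfrak m,\qquad\text{with }\mathfrak m\ge0 .
\end{equation}
The collision term has zero integral. Therefore
\begin{equation}\label{L1}
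\sup_{t\in I}\|g(t)\|_{L^1_{x,v}}+\|\mathfrak m\|_{L^1(I\times\R^6)}\le C\mu_n(K).
\end{equation}

\smallskip\noindent
\emph{Step 2: $L^2$ estimate.} Multiply \eqref{level} by $2g$, use \eqref{square} and integrate. Since $g\le A'w$ and $|c_{G_n}|\le C\jb v^{\gamma_+}$, we have $g^2+|c_{G_n}|g^2\le Cg$. With \eqref{L1} this gives
\begin{equation}\label{L2}
\int_I\!\iint\big(g^2+D_{G_n}(g)\big)\dd v\dd x\dd t\le C\mu_n(K).
\end{equation}

\smallskip\noindent
\emph{Step 3: small velocity scales.} Let $\chi=\chi_1(x)\chi_2(v)$ be a smooth cutoff equal to $1$ on $|X|\le R$. Put $\bar g=\chi g$ and $\bar g_\delta=\varrho_\delta*\bar g$. If $(t,x,v)\in S_n$, then $\int G_n(t,x,u)\dd u\ge\eta$. So Lemma~\ref{coercive} applies at every such $(t,x)$, and \eqref{L2} gives
\begin{equation}\label{small}
\int_{S_n}|\bar g-\bar g_\delta|^2\le\frac{C\mu_n(K)}{m_n(1/\delta)} .
\end{equation}

\smallskip\noindent
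\emph{Step 4: large velocity scales.} We have
\[
(\partial_t+v\cdot\nabla_x)\bar g=\chi\,Tg+g\,T\chi+x\cdot\nabla_v\bar g=:\Sigma .
\]
By \eqref{level} and Lemma~\ref{dual},
\[
\|\Sigma(t,x,\cdot)\|_*\le C\int\big(g+\One_{S_n\cap\{g>0\}}+\mathfrak m\big)\dd v .
\]
Hence Lemma~\ref{average} applies to $\bar g$, with $C\mu_n(K)$ in place of $\mu$. Take $\phi=c\delta^5\varrho_\delta(v_0-\cdot)$ and integrate over $|v_0|\le R$. For $0<d\le1$ we get
\begin{equation}\label{large}
|S_n\cap\{\bar g_\delta>d\}|\le C\,d^{-3}\delta^{-15}\mu_n(K)^{22/21}.
\end{equation}

\smallskip\noindent
\emph{Step 5: iteration.} Let $K+d\le K_0+1$. On $S_n\cap\{f_n>(K+d)W^\Lambda\}$ we have $\bar g\ge cd$. So one of $|\bar g-\bar g_\delta|$ and $\bar g_\delta$ is at least $cd/2$ there. Combine \eqref{small} and \eqref{large}, and let $n\to\infty$ with $\delta$ fixed. By \eqref{mn},
\[
\mu(K+d)\le Cd^{-3}\big(\delta^{2s}\mu(K)+\delta^{-15}\mu(K)^{22/21}\big)\qquad\text{for all }0<\delta\le1 .
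\]
We may assume $\mu(K_0)\le1$. The choice $\delta=\mu(K)^{1/630}$ then yields
\[
\mu(K+d)\le Cd^{-3}\mu(K)^{1+\vartheta},\qquad \vartheta=s/315 .
\]
Let $K_j=K_0+d_0(1-2^{-j})$. If $\mu(K_0)\le c\,d_0^{3/\vartheta}$, induction gives $\mu(K_j)\le8^{-j/\vartheta}\mu(K_0)$. Since $\mu(K_0)\le C\epsilon$, this applies when $\epsilon$ is small. As $\mu$ is non-increasing, $\mu(K_0+d_0)=0$. The conclusion follows from \eqref{L1}.
\end{proof}

\section{Nonlinear Local Theory}\label{local}

We approximate \eqref{lens} by
\begin{equation}\label{trunc}
Tf_n=\kappa\,Q_n(f_n,f_n),\qquad f_n(t_0)=f_0\ge0,\qquad \|f_0\|_k<\infty .
\end{equation}
By \eqref{bounded}, Picard iteration along characteristics gives a unique local solution. Composed with the characteristic flow, it is continuous in time with values in $L^\infty_k$. It continues as long as its norm is bounded. It is non-negative, since Gronwall's inequality applies to $\|(f_n)_-\|_k$.

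The mass is conserved when it is finite. More generally,
\begin{equation}\label{Hthm}
\cH(f_n(t)|M(t))\le\cH(f_0|M(t_0)).
\end{equation}
To see this for $M\ne0$, assume that the right side is finite. Then $f_0\jb X^2\in L^1$. This property propagates, because the kernel and $\int f_n\dd v$ are bounded. Replace $f_0$ by $f_0+\delta M(t_0)$. The solution is then bounded below by a multiple of $M$, so $|\log f_n|\le C_{n,\delta}\jb X^2$. This justifies the usual H-theorem, since $\log M$ is a collision invariant annihilated by $T$. Let $\delta\to0$, using continuous dependence in $L^\infty_k$ and Fatou's lemma.

\begin{lem}\label{step}
Let $A'>0$ and $0\le t_0<t_1\le\pi/2$, with $\lambda^{A'}(t_1)-\lambda^{A'}(t_0)\le\log2$. If $\|f_0\|_k\le A'/7$, then for every $n$ the solution $f_n$ exists on $[t_0,t_1]$ and satisfies $f_n\le A'w$.
\end{lem}

\begin{proof}
As long as $f_n\le A'w$, the function $W^{A'}$ is a supersolution of \eqref{lin} with $G=f_n$. By comparison, $f_n\le\frac17A'e^{-\lambda^{A'}(t_0)}W^{A'}\le\frac67A'w$. A continuity argument finishes the proof.
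\end{proof}

\begin{lem}\label{limit}
Let $f_n$ solve \eqref{trunc} on $[t_0,t_1]\subset[0,\pi/2]$, with $f_n\le A'w$. Along a subsequence, $f_n(t)\rightharpoonup f(t)$ weakly-$*$ for every $t$. The limit is a weak solution of \eqref{lens} with $f(t_0)=f_0$, and $\cH(f(t)|M(t))\le\cH(f_0|M(t_0))$.
\end{lem}

\begin{proof}
By Lemma~\ref{dual} and $\kappa\in L^1$, the functions $t\mapsto\iint f_n\phi$ are equicontinuous for $\phi\in C_c^2$. This gives the convergence for every $t$. The same lemma shows that $(\partial_t+v\cdot\nabla_x)f_n$ is bounded in $L^2_{t,x}H^{-4}_v$, locally in $\{t<\pi/2\}$. By the averaging lemma of \cite{DLM} and the bound $f_n\le A'w$, the averages $\int(f_n/w)\,\phi\dd v$ converge in $L^2_{\rm loc}$ for every $\phi\in L^1(\R^3)$.

By \eqref{An} and \eqref{k}, $ww_*\Gamma_n\cA_n\phi\to ww_*|z|^\gamma\cA\phi$ in $L^1({\rm d}v\dd v_*)$. Approximating this limit by finite sums of tensor products, we can pass to the limit in \eqref{weak}. The last assertion follows from \eqref{Hthm} and the weak lower semicontinuity of $\cH$.
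\end{proof}

\section{Nonlinear Global Theory}\label{global}

Fix $\Lambda\ge1$ with $2M\le\Lambda w$ for all $t$, and set $C_0=3e^{\lambda^\Lambda(\pi/2)}$. Then $w\le W^\Lambda\le C_0w$. By convexity, $(f-2M)_+\le2(f\log\frac fM-f+M)$ when $M\neq0$. So in all cases
\begin{equation}\label{excess}
\|(f-\Lambda w)_+\|_{L^1_{x,v}}\le2\,\cH(f|M).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
(a) Let $f_n$ solve \eqref{trunc} with $t_0=0$. Put $g=f_n-M$ and $\delta=\|g(0)\|_k$; we may assume $\delta>0$. Since $Q_n(M,M)=0$,
\begin{equation}\label{pert}
Tg=\kappa\,Q_n(f_n,g)+\kappa\,Q_n(g,M).
\end{equation}
Lemma~\ref{weights} gives $|Q_n(g,M)|\le C_M\|g\|_k\nu w$. Let $N=2C_1\Lambda+6C_M$, $W=W_{N,k}$ and $\delta_*=e^{-\lambda_N(\pi/2)}/6$.

As long as $|g|\le2\delta W$, we have $\|g(t)\|_k\le6\delta e^{\lambda_N(t)}\le1$, and so $f_n\le2\Lambda w$. By \eqref{C1} and \eqref{TW}, both functions $\pm g-\delta W$ are then subsolutions of \eqref{lin} with $G=f_n$. Hence $|g|\le\delta W$. By continuity this bound holds on all of $[0,\pi/2]$, and Lemma~\ref{limit} gives the solution.

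\smallskip\noindent
(b) Let $A'=14C_0A$. Choose $0=t_0<t_1<\dots<t_J=\pi/2$ with $\lambda^{A'}(t_{j+1})-\lambda^{A'}(t_j)\le\log2$. Put $K_j=A+j/J\le2A$. We construct $f$ on $[0,t_j]$ for $j=0,\dots,J-1$, with
\begin{equation}\label{induct}
f(t_j)\le K_jW^\Lambda(t_j),\qquad \cH(f(t_j)|M(t_j))\le\cH(f(0)|M(0))\le\epsilon_* .
\end{equation}
This is true for $j=0$. Assume it for some $j\le J-1$. Then $\|f(t_j)\|_k\le2C_0A=A'/7$. By Lemma~\ref{step}, the solutions $f_n$ of \eqref{trunc} with datum $f(t_j)$ exist on $[t_j,t_{j+1}]$ and satisfy $f_n\le A'w$. Lemma~\ref{limit} extends $f$ to $[0,t_{j+1}]$, with $f\le A'w$ and with the entropy inequality. If $j=J-1$, the construction is complete.

If $j<J-1$, then $t_{j+1}<\pi/2$. By \eqref{Hthm} and \eqref{excess}, the $f_n$ have bounded mass and $\|(f_n(t)-\Lambda w)_+\|_{L^1}\le2\epsilon_*$. Apply Proposition~\ref{DG} with $G_n=f_n$, initial level $K_j$ and $d_0=1/J$. If $\epsilon_*$ is small, the limit satisfies $f(t_{j+1})\le K_{j+1}W^\Lambda(t_{j+1})$, which is \eqref{induct} for $j+1$. Only finitely many conditions are imposed on $\epsilon_*$. This proves (b), for any $C_*\ge14C_0$.

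\smallskip\noindent
\emph{Scattering.} Let $\phi_t$ be the solution of $T\phi_t=0$ with $\phi_0=\phi\in C^2_c(\R^6)$. By \eqref{An}, $|\frac{\rm d}{{\rm d}t}\iint f\phi_t|\le C_\phi\kappa$. Since $\int_t^{\pi/2}\kappa\le C(1+\tan t)^{-2-\gamma}$, this is \eqref{scatter} in the original variables.
\end{proof}

\begin{rmk}\label{sharp}
Let $-3<\gamma\le-2$, and let $F$ be a weak solution with $\|F^\sharp(t)\|_k\le C$ such that $F^\sharp(t)\to F_\infty$ in $L^1_{\rm loc}$. Then $f(t)$ has a strong limit $f_\infty$ as $t\to\pi/2$, and $\iint Q(f,f)\phi_t$ converges. The integral of $\kappa\iint Q(f,f)\phi_t$ in time is bounded, whereas $\kappa\notin L^1$. It follows that $Q(f_\infty,f_\infty)=0$. In the original variables, $F_\infty(\cdot,v)$ must be a collisional equilibrium, as a function of $x$, for almost every $v$. For $\gamma>-2$ there is no such constraint. Indeed, for $\cM=0$ and $\|F_0\|_k=\delta\le\delta_*$, the proof above gives $\iint(F_\infty-F_0)\phi=O(\delta^2)$.
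\end{rmk}

\section{Classical Solutions}\label{regular}

In this section $s<1$ and $k\ge14+\frac4{1-s}$. In particular $k>18$ and $k_*=7$. The six vector fields
\[
Z=(\cos t\,\nabla_x-\sin t\,\nabla_v,\ \ \sin t\,\nabla_x+\cos t\,\nabla_v)
\]
form an orthonormal frame. They commute with $T$, and they obey the Leibniz rule with respect to $Q_n$. We adapt the Bernstein method for degenerate parabolic equations \cite{Ole}. It uses the inequality $|\nabla f|^2\le Cf\sup|\nabla^2f|$ for non-negative functions as a substitute for ellipticity.

\begin{proof}[Proof of Theorem~\ref{classical}]
Let $f=f_n$ solve \eqref{trunc} with $t_0=0$. Put $g=f-M$ and $U=Z^2g$. By \eqref{bounded}, the differentiated equations propagate $\|\nabla f\|_9+\|\nabla^2f\|_9$, and $U$ is continuous in $L^\infty_9$ along the flow. Let
\[
A'=2C_0A,\qquad K=1+\big(A+\|\nabla^2M(0)\|_9\big)^2,\qquad W=W_{N,18},
\]
where $N$ is fixed in Step 3 in terms of $A$ and $M$. We assume that, on some time interval starting at $0$,
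\begin{equation}\label{boot}
f\le A'w,\qquad |U|^2\le2KW ,
\end{equation}
and we improve both bounds by a factor of $2$. Under \eqref{boot}, $\|U\|_9\le B:=(6Ke^{\lambda_N(\pi/2)})^{1/2}$. Below, $C$ is independent of $N$ and $B$. The symbol $o(1)$ denotes quantities that tend to $0$ with $\epsilon_*$ for fixed $B$, uniformly in $n$ and $t$.

\smallskip\noindent
\emph{Step 1: lower order norms.} By \eqref{Hthm} and the Csisz\'ar--Kullback inequality, $\|g\|_{L^1}=o(1)$. Interpolating with \eqref{boot} gives $\|g\|_{L^\infty}=o(1)$, and then
\begin{equation}\label{low}
\|g\|_{k-1}+\|Zg\|_{(k+8)/2}=o(1).
\end{equation}
So for small $\epsilon_*$ the set $S$ of Lemma~\ref{defect}, with $G=f$, is empty. By comparison, $f\le AW^\Lambda\le\frac12A'w$. Also $\|Zf\|_9\le C$.

\smallskip\noindent
\emph{Step 2: the equation for $U$.} Differentiating \eqref{pert} twice,
\[
TU=\kappa\big[Q_n(f,U)+R_1+R_2+R_3\big],\qquad R_1=Z^2Q_n(g,M),\quad R_2=Q_n(Z^2f,g),
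\]
where $R_3$ is the sum of the matrix $Q_n(Zf,Zg)$ and its transpose. By Lemma~\ref{weights},
\[
|R_1|\le C(1+\|U(t)\|_9)\,\nu w_9 .
\]
For $R_2$ take $\varsigma=1+s$. For $h\le\jb X/2$,
\[
\big|\Av[g(X')-g(X)]\big|\le C\min\{Bh^2w_9,\ o(1)w_{k-1}\}\le o(1)\,(h/\jb X)^\varsigma w_9 ,
\]
because $(k-10)(1-s)/2\ge2$. So Lemma~\ref{weights} gives $|R_2|\le o(1)\nu w_9$.

For $R_3$ we use \eqref{rep} and split the integral at $h=\delta:=\delta_0\jb X^{-s/(1-s)}$, where $\delta_0=\delta_0(B)\le\frac12$. By \eqref{low} and Lemma~\ref{weights}(a), the zeroth order term and the jumps with $h>\delta$ contribute at most
\[
o(1)\,\nu\big[(\jb X/\delta)^{2s}w_{(k+8)/2}+w_9\big]\le o(1)\,\nu w_9 .
\]
Let $R_3'$ be the contribution of the jumps with $h\le\delta$. Since $\Av e=0$,
\[
\big|\Av[Zg(v+he)-Zg(v)]\big|\le h\,\Av\ \frac1h\int_0^h|U(v+h'e)-U(v)|\dd h' .
\]
For fixed $u$, the measure $\beta_n\tilde\Gamma\dd\theta$ has a density $p(h)$ on $(0,r)$. By \eqref{kernel}, $p$ is comparable to a non-increasing function, with absolute bounds on the ratio in terms of the kernel. Hardy's inequality therefore gives $\int p\,(\frac1h\int_0^h|\Phi|)^2\dd h\le C\int p\,|\Phi|^2\dd h$ for every $\Phi$. Moreover $\int\beta_nh^2\One_{h\le\delta}\dd\theta\le Cr^{2s}\delta^{2-2s}$. By the Cauchy--Schwarz inequality,
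\[
|R_3'|^2\le C\,D_f(U)\,\delta^{2-2s}\int\frac{|Zf(u)|^2}{f(u)}\,r^{\gamma+2s}\dd u .
\]
Since $f\ge0$ and $f+|\nabla^2f|\le C_Bw_9$, Taylor's formula on unit balls gives $|Zf|^2\le C_Bfw_9$. By Lemma~\ref{weights}(a), the last integral is at most $C_B\jb X^{2s}\nu$. We choose $\delta_0$ so small that $|R_3'|^2\le\nu D_f(U)$. Then
\[
2|U||R_3'|\le D_f(U)+\nu|U|^2 .
\]

\smallskip\noindent
\emph{Step 3: comparison.} Now use \eqref{square} and $|c_f|\le C\nu$. The terms $D_f(U)$ cancel, and for small $\epsilon_*$ we obtain
\[
T|U|^2\le\kappa Q_n(f,|U|^2)+C_2\,\kappa\nu\,(1+\|U(t)\|_9^2)\,w_{18},
\]
with $C_2$ independent of $N$, $B$ and $n$. By \eqref{boot}, $1+\|U(t)\|_9^2\le7Ke^{\lambda_N(t)}$. Fix $N=C_1A'+7C_2$. Then \eqref{C1} and \eqref{TW} show that $|U|^2-KW$ is a subsolution of \eqref{lin} with $G=f$. Hence $|U|^2\le KW$. By continuity, \eqref{boot} holds on $[0,\pi/2]$ for every $n$.

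\smallskip\noindent
\emph{Step 4: the limit.} A subsequence of $f_n$ and $\nabla f_n$ converges locally uniformly. The limit $f$ satisfies $f\le A'w$ and $|\nabla^2f|\le Cw_9$. Since $s<1$, dominated convergence in \eqref{rep} shows that $Q(f,f)$ is continuous and is the pointwise limit of $Q_n(f_n,f_n)$. So $f$ is a classical solution. Lemma~\ref{weights} with $\ell=7$ gives $|Q(f,f)|\le C\nu w_7\le Cw_6$. Integration along characteristics yields the stated convergence to $F_\infty$.

\smallskip\noindent
\emph{Step 5: uniqueness.} Let $f_1,f_2$ be two solutions in the stated class, on $[0,t_1]$ with $t_1<\pi/2$. Their difference $g$ satisfies $g(0)=0$, $|g|\le Cw_9$ and
\[
Tg=\kappa\big[Q(f_1,g)+Q(g,f_2)\big],\qquad |Q(g,f_2)|\le C\|g\|_7\,\nu w_7 .
\]
Let $W=W_{N,7}$ for some $N$, and let $\delta>0$. Suppose that $|g|<\delta W$ fails somewhere. Since $g$ decays faster than $W$, there is a first contact point, say with $g=\delta W$. At this point $Tg\ge\delta\,TW$ and $Q(f_1,g)\le\delta\,Q(f_1,W)$, and $\|g(t)\|_7\le3\delta e^{\lambda_N}$. Hence $TW\le C\kappa e^{\lambda_N}\nu w_7$ there, with $C$ independent of $N$. For $N\ge C$ this contradicts \eqref{TW}. Letting $\delta\to0$ gives $f_1=f_2$.
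\end{proof}

\end{document}
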